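\documentclass[11pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\GL}{\mathrm{GL}}
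\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\pot}{[\![t]\!]}
\newcommand{\rpot}{(\!(t)\!)}
\numberwithin{equation}{section}

\begin{document}

\title{On Hilbert's twenty-first problem for reductive groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every completely reducible local system on a punctured sphere, with
values in any connected reductive group, is the monodromy of a Fuchsian system. We also
determine the groups for which all local systems are Fuchsian, and obtain analogous
results for Birkhoff's problem and, for classical groups, in every genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Hilbert's twenty-first problem asks whether a linear representation of the fundamental
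group of a punctured sphere is the monodromy of a differential system with simple poles
at the punctures and no other singularities. Plemelj's argument \cite{Ple08} gives such a
system when one local monodromy is semisimple, and Dekkers \cite{Dek79} showed that in
rank two it always exists. Bolibrukh \cite{Bol90} found counterexamples in higher rank.
Soon afterwards he and Kostov \cite{Bol92,Kos92} proved the main positive result of the
subject: the answer is yes for irreducible representations. The book of
Anosov--Bolibruch \cite{AB94} gives a full account of these developments.

In this article we treat the problem for an arbitrary connected reductive structure
group. Local systems with such structure groups are the basic objects of non-abelian
Hodge theory and of the geometric Langlands program. The results for $\GL_n$ do not apply
to them, because the system that they produce in a faithful representation need not
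preserve the tensors that cut out the group.\\

Let $G$ be a connected reductive group over $\bbC$ with Lie algebra $\fg$. Let $X$ be a
smooth projective connected complex curve, let $S\subset X$ be a finite non-empty set, and
let $\rho\colon\pi_1(X\setminus S)\to G$ be a homomorphism. We call $\rho$
\textit{completely reducible} if the Zariski closure of its image is reductive, possibly
disconnected. This holds when $\rho$ is \textit{irreducible}, that is, when its image lies
in no proper parabolic subgroup. For $X=\bbP^1$ we call $\rho$ \textit{Fuchsian} if it is
the monodromy of a connection on the trivial $G$-bundle with logarithmic poles along $S$.
In a coordinate $z$ with $\infty\notin S$, such a connection reads
\begin{equation*}
 d+\sum_{x\in S}R_x\frac{dz}{z-x},\qquad R_x\in\fg,\quad \sum_{x\in S}R_x=0.
\end{equation*}
In positive genus the role of the trivial bundle is played by semistable bundles. We
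prove:

\begin{theorem}\label{mainthm}
Suppose that $\rho$ is completely reducible, or that its local monodromy at some point of
$S$ is semisimple.
\begin{enumerate}
\item If $X=\bbP^1$, then $\rho$ is Fuchsian.
\item If $X$ has any genus and $G$ is one of $\GL_n$, $\SL_n$, $\Sp_n$, $\SO_n$, then
$\rho$ is the monodromy of a connection with logarithmic poles along $S$ on a semistable
$G$-bundle.
\end{enumerate}
\end{theorem}

Let us compare this with earlier work. For $\GL_n$, part (1) consists of the theorems of
Plemelj and Bolibrukh--Kostov. The irreducible case of part (2) for $\GL_n$ is due to
Esnault--Viehweg \cite{EV99}, who rely on a lemma of Gabber, and Esnault--Hertling
\cite{EH01} showed that it can fail for reducible representations. For general $G$, the
local theory was developed by Babbitt--Varadarajan \cite{BV83}, systems with values in
$\fg$ were considered by Giorgadze \cite{Gio02}, and Boalch \cite{Boa11} established a
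local Riemann--Hilbert correspondence for parahoric connections. Biswas--Heu--Hurtubise
\cite{BHH16} approached the semistability of the underlying $G$-bundle by deforming the
pointed curve isomonodromically. Landesman--Litt \cite{LL24} have since shown that such a
deformation need not become semistable. In Theorem~\ref{mainthm} the pair $(X,S)$ is fixed
and arbitrary.

We deduce Theorem~\ref{mainthm} from Theorem~\ref{thm-extension}, which allows irregular
singularities and extends to every $G$ the irreducible case of the work of
Bolibruch--Malek--Mitschi \cite{BMM06}. It also applies to Birkhoff's problem of putting a
germ of a connection in polynomial form, giving the following extension of Bolibrukh's
theorem \cite{Bol94} for $\GL_n$. We write $\bbC\{t\}$ for the ring of convergent power
series.

\begin{corollary}\label{maincorollary}
Let $r\geq 0$ and $A\in t^{-r}\fg\otimes\bbC\{t\}$. Suppose that the germ $d+A\,dt/t$ is
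completely reducible in the sense of Definition~\ref{def-irreducible}. Then an element of
$G(\bbC\{t\})$ transforms it into
\begin{equation*}
 d+(A_0+A_1t^{-1}+\dots+A_rt^{-r})\frac{dt}{t},\qquad A_i\in\fg.
\end{equation*}
\end{corollary}

Our last result answers Hilbert's question in its unrestricted form for every $G$. It
shows that the hypothesis on $\rho$ in Theorem~\ref{mainthm}(1) can rarely be omitted, and
not even for $\SL_2$.

\begin{theorem}\label{thm-classification}
All homomorphisms $\pi_1(\bbP^1\setminus S)\to G$ are Fuchsian, for all $S$, if and only if
the center of $G$ is connected and the adjoint group $G_\ad$ is a (possibly empty) product
of copies of $\PGL_2$. For any other $G$ there is a counterexample with $|S|\leq 4$.
\end{theorem}

Here is an outline of the proof of Theorem~\ref{mainthm}(1) for irreducible $\rho$. Fix
$x\in S$ and a Borel pair $T\subset B\subset G$. We extend the local system to a bundle $E$
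with a frame at $x$ in which the connection matrix lies in the Lie algebra of $B$. Each
cocharacter $\lambda$ of $T$ defines a modification $E^\lambda$ of $E$ at $x$. When
$\lambda$ moves deep into the anti-dominant chamber, the matrix becomes diagonal to high
order, while irreducibility keeps the Harder--Narasimhan type of $E^\lambda$ bounded. From
there, every further modification of bounded size has a logarithmic pole. This plan is the
one used for $\GL_n$ in \cite{Bol92,EV99}.

It remains to find a modification of bounded size that is trivial. Let $\nu$ be the
Harder--Narasimhan type. For some element $w$ of the Weyl group, the modification of type
$w\nu$ lies in the open orbit determined by the Harder--Narasimhan reduction. On that orbit
the reduction persists and its degree drops by exactly $\nu$. This way of following a
modification through a parabolic reduction is used on the Fargues--Fontaine curve by
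Gleason--Louren\c{c}o \cite[\S 3]{GL22}. Here it takes the place of Bolibrukh's permutation
lemma. In positive genus we instead lower the number of sections of a general twist, one at
a time. This last step is the only one that restricts $G$. We do not know whether
Theorem~\ref{mainthm}(2) holds for all $G$, for example for spin and exceptional groups.\\

The article is organized as follows. In \S2 we collect the local facts that we need, bound
Harder--Narasimhan types, and construct semistable modifications. In \S3 we prove
Theorem~\ref{mainthm} and Corollary~\ref{maincorollary}, and in \S4 we prove
Theorem~\ref{thm-classification}.

\section{Modifications along a maximal torus.}
\subsection{Frames and connection matrices}
Fix a maximal torus and a Borel subgroup $T\subset B=TU\subset G$, with Lie algebras
$\ft\subset\fb=\ft\oplus\fn$. The roots of $\fn$ are positive, $U^-$ is the opposite
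unipotent group, and $\delta_G\in X_*(T)$ is the sum of the positive coroots. Thus
$\langle\alpha,\delta_G\rangle\geq 2$ for every positive root $\alpha$.

Let $t$ be a local coordinate at $x\in X$. A \textit{frame} of a $G$-bundle is a section of
it. By Beauville--Laszlo gluing, a $G$-bundle on $X\setminus\{x\}$ and a frame $e$ over
$\bbC\rpot$ determine a $G$-bundle $E$ on $X$ of which $e$ is a frame over $\bbC\pot$. For
$\lambda\in X_*(T)$ we let $E^\lambda$ be the bundle determined by $e\,t^\lambda$. With this
convention, multiplying the frame of a line bundle by $t^k$ lowers its degree by $k$.

In a frame $e$, a connection has the form $d+A\,dt/t$, and we call $A$ its
\textit{matrix}. The matrix in the frame $eh$ is
\begin{equation}\label{eq-gauge}
 \Ad(h^{-1})A+t\,h^{-1}\frac{dh}{dt}.
\end{equation}
In particular, the matrix in the frame $e\,t^\lambda$ is $\Ad(t^{-\lambda})A+\lambda$. The
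\textit{Poincar\'e rank} of the connection on $E$ at $x$ is the least $r\geq 0$ such that
$A\in t^{-r}\fg\pot$. A pole is logarithmic when this rank is $0$.

\begin{definition}\label{def-irreducible}
A $G$-connection over $\bbC(X)$, or over the fraction field of $\bbC\{t\}$, is
\textit{irreducible} if it preserves no reduction to a proper parabolic subgroup. It is
\textit{completely reducible} if it is induced from an irreducible $M$-connection for some
standard Levi subgroup $M\subseteq G$. A $G$-connection over $\bbC(X)$ is
\textit{unramified at $x$} if its matrix lies in $\fb\rpot$ for some frame over $\bbC\rpot$.
\end{definition}

The first lemma is standard, compare with \cite{BV83}. We include it because we need the
shape of the matrix.

\begin{lemma}\label{lemma-local-model}
Every element of $G$ is conjugate to the monodromy of $d+A\,dt/t$ for some $A\in\fb[t]$. If
the element is semisimple, we may take $A\in\ft$.
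\end{lemma}
\begin{proof}
After conjugation, the Jordan decomposition of the element is $\gamma_s\gamma_u$ with
$\gamma_s=\exp(-2\pi i s)$, $s\in\ft$, and $\gamma_u=\exp(-2\pi i n)$,
$n=\sum_\alpha n_\alpha\in\fn$. As $\gamma_s$ fixes $n$, we have $\alpha(s)\in\bbZ$ whenever
$n_\alpha\neq0$. Subtracting a large integral multiple of $\delta_G$ from $s$ makes these
integers negative. The function $t^{-s}t^{-n}$ has monodromy $\gamma_s\gamma_u$, and it is
horizontal for $A=s+\sum_\alpha t^{-\alpha(s)}n_\alpha$.
\end{proof}

Gluing these models to the flat bundle attached to $\rho$ gives a holomorphic $G$-bundle on
$X$ with a logarithmic connection of monodromy $\rho$. Both are algebraic by GAGA.

From now on we fix a faithful representation $V$ of $G$. For the groups in
Theorem~\ref{mainthm}(2) we take the standard representation and the diagonal torus.

\begin{lemma}\label{lemma-minimal-rank}
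Suppose that a connection has matrix $a+n$ in some frame, with $a\in\ft\rpot$ and
$n\in\fn\rpot$. If it has Poincar\'e rank $r$ in some other frame, then
$a\in t^{-r}\ft\pot$.
\end{lemma}
\begin{proof}
A complete $B$-stable flag of $V$ gives a flag of $V\rpot$ preserved by the connection. Its
successive quotients have matrices $\chi(a)$, where $\chi$ runs over the weights of $V$. The
second frame gives a lattice of Poincar\'e rank at most $r$, which induces such a lattice in
each quotient. In rank one, \eqref{eq-gauge} changes the matrix only by an element of
$\bbC\pot$. Hence $\chi(a)\in t^{-r}\bbC\pot$ for all weights $\chi$, and these span $\ft^*$.
\end{proof}

\begin{lemma}\label{lemma-levi}
Let $M$ be a standard Levi subgroup. An $M$-connection is unramified at $x$ as soon as the
induced $G$-connection is.
\end{lemma}
\begin{proof}
Choose an $M$-frame over $\bbC\rpot$, with matrix $A\in\fm\rpot$. By hypothesis there is a
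point $\sigma\in(G/B)(\bbC\rpot)$ that is horizontal for $d+A\,dt/t$. Let $\zeta$ be a
cocharacter with centralizer $M$. By properness, $c\mapsto\zeta(c)\sigma$ extends to a
morphism from the affine line over $\bbC\rpot$ to $G/B$. Since $\zeta(c)$ fixes $A$, its
value at each $c\in\bbC^\times$ is horizontal. The equation for horizontality is algebraic
in $c$, so the value $\sigma_0$ at $c=0$ is horizontal as well. Now $\sigma_0$ is fixed by
$\zeta$, and each connected component of $(G/B)^\zeta$ is $M$-equivariantly isomorphic to
$M/(B\cap M)$. Thus $\sigma_0$ is an invariant reduction to $B\cap M$, and we take a frame
of this reduction.
\end{proof}

\subsection{Harder--Narasimhan types of irreducible connections}
We use the following facts, for which see \cite[\S10]{AB83}, \cite{RR84} and \cite{BH04}.
A $G$-bundle $E$ on $X$ has a canonical reduction $E_P$ to a standard parabolic, and a
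dominant \textit{type} $\nu\in X_*(T)_\bbQ$. The Levi factor of $P$ is the centralizer of
$\nu$, so that $E$ is semistable exactly when $\nu$ is central. For a representation $V'$
of $P$, the associated vector bundle $E_P(V')$ has a filtration with semistable quotients
whose slopes are the numbers $\langle\chi,\nu\rangle$, for $\chi$ a weight of $V'$. When
$V'$ is a representation of $G$, these numbers are the Harder--Narasimhan slopes of $E(V')$.

We let $\|E\|$ be the largest absolute value of a Harder--Narasimhan slope of $E(V)$. If
$\|E\|=0$, then $\nu=0$ and $E$ is semistable. If $D$ is an effective divisor, then
\begin{equation}\label{eq-comparison}
 E(V)(-D)\subseteq E'(V)\subseteq E(V)(D)\quad\Longrightarrow\quad
 \|E'\|\leq\|E\|+\deg D.
\end{equation}
Let $g$ denote the genus of $X$ and $\omega$ its canonical bundle.

\begin{lemma}\label{lemma-gaps}
Let $E$ be a $G$-bundle of type $\nu$ with an irreducible connection whose poles are bounded
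by an effective divisor $D$. Then $\langle\alpha,\nu\rangle\leq\max(0,2g-2+\deg D)$ for
every simple root $\alpha$.
\end{lemma}
\begin{proof}
Suppose that this fails for $\alpha$, and let $Q$ be the maximal standard parabolic whose
Levi factor omits $\alpha$. Then $P\subseteq Q$, so $E_P$ induces a reduction $E_Q$. Its
second fundamental form is a section of $E_P(\fg/\mathfrak q)\otimes\omega(D)$. Every weight
$\chi$ of $\fg/\mathfrak q$ is a negative root involving $\alpha$, so
$\langle\chi,\nu\rangle\leq-\langle\alpha,\nu\rangle$. The bundle is therefore filtered by
semistable bundles of negative slope, and the section vanishes. This means that the
connection preserves $E_Q$, against irreducibility.
\end{proof}

\subsection{Semistable modifications}
For a vector bundle $W$ on $X$, let $h(W)$ be the minimum of $h^0(W\otimes L)$ over
$L\in\Pic^{g-1}(X)$. It is attained on a dense open subset. The involution
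$L\mapsto L^\dagger=\omega\otimes L^{-1}$ preserves $\Pic^{g-1}(X)$, so Riemann--Roch and
Serre duality give
\begin{equation}\label{eq-rr}
 h(W)-h(W^*)=\deg W.
\end{equation}
If $\deg W=0$ and $h(W)=0$, then $W$ is semistable, because a subbundle of positive degree
would have $h>0$. The next lemma is in the spirit of \cite{Ray82}.

\begin{lemma}\label{lemma-general-twist}
Suppose that $h(W)>0$, and let $L\in\Pic^{g-1}(X)$ be general.
\begin{enumerate}
\item Some section of $W\otimes L$ does not vanish at $x$.
\item The pairing $H^0(W\otimes L)\times H^0(W^*\otimes L^\dagger)\to H^0(\omega)$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
For a general point $y$ we have $h^0(W\otimes L(-y))<h(W)$. By semicontinuity
$h^0(W\otimes L')<h(W)$ for general $L'\in\Pic^{g-2}(X)$. This applies to $L'=L(-x)$ and
proves (1).

The function $h^0(W\otimes -)$ is constant near $L$ on the smooth variety $\Pic^{g-1}(X)$.
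Hence every section $s$ of $W\otimes L$ extends to every first order deformation of $L$. In
other words, $\xi\cup s=0$ in $H^1(W\otimes L)$ for all $\xi\in H^1(\calO_X)$. Serre duality
turns this into (2).
\end{proof}

\begin{proposition}\label{prop-modification}
Suppose that $X=\bbP^1$, or that $G$ is one of $\GL_n$, $\SL_n$, $\Sp_n$, $\SO_n$. For every
$c\geq0$ there is a finite set $\Lambda_c\subset X_*(T)$ with the following property. Given
a $G$-bundle $E$ with $\|E\|\leq c$ and any frame $e$ of $E$ over $\bbC\pot$, there is
$\lambda\in\Lambda_c$ such that $E^\lambda$ is semistable, and trivial if $X=\bbP^1$.
\end{proposition}
\begin{proof}
Suppose first that $X=\bbP^1$. By Grothendieck's theorem \cite{Gro57}, $E$ is induced from
a $T$-bundle. Hence it has a reduction $E_B$ with
$E_B(\chi)\cong\calO(\langle\chi,\nu\rangle)$ for all characters $\chi$, where
$\nu\in X_*(T)$ is dominant. The bound $\|E\|\leq c$ leaves finitely many possibilities for
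$\nu$, and we let $\Lambda_c$ be the union of their Weyl orbits.

Choose $h\in G(\bbC\pot)$ such that $eh$ is a frame of $E_B$. The open sets $\dot wU^-B$
cover $G$, where $\dot w$ runs over representatives of the Weyl group. As $\bbC\pot$ is
local, we can write $h=\dot wub$ with $u\in U^-(\bbC\pot)$ and $b\in B(\bbC\pot)$. Then
$f=e\dot wu$ is again a frame of $E_B$, and
\begin{equation}\label{eq-open-orbit}
 f\,t^\nu=e\,t^{w\nu}\cdot\dot w\,(t^{-\nu}u\,t^{\nu}).
\end{equation}
Since $\nu$ is dominant, $t^{-\nu}u\,t^\nu$ lies in $U^-(\bbC\pot)$. So the $B$-bundle $E'_B$
determined by the frame $f\,t^\nu$ is a reduction of $E^{w\nu}$. All the line bundles
$E'_B(\chi)$ have degree $0$, and $E'_B$ therefore reduces to $U$. It is trivial because
$H^1(\bbP^1,\calO)=0$. This proves the proposition for $\bbP^1$.

Now let $X$ be arbitrary and let $G$ be classical. Put $W=E(V)$. The frame is a basis
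$(e_i)$ of $W$ over $\bbC\pot$. We have $\deg W=0$ unless $G=\GL_n$. In that case we
first replace $e_1$ by $t^{\deg W}e_1$, and note that $|\deg W|\leq nc$. By
\eqref{eq-comparison} we may thus assume that $\deg W=0$ and that the slopes of $W$ are at
most $(n+1)c$. A non-zero section of $W\otimes L$ cannot vanish on a divisor of degree
larger than $(n+1)c+g-1$, so
\begin{equation*}
 h(W)\leq n\big((n+1)c+g\big).
\end{equation*}
It is now enough to show that if $h=h(W)>0$, then a cocharacter from a fixed finite set
lowers $h(W)$ by one and keeps the degree equal to $0$.

Let $W_i\subset W$ be the subsheaf obtained by replacing $e_i$ with $te_i$. We call $i$
\textit{active} for $W$ if $h(W_i)=h(W)-1$. Equivalently, for general $L$ some section of
$W\otimes L$ has non-zero $i$-th coordinate at $x$. By Lemma~\ref{lemma-general-twist}(1),
an active index exists.

Let $G$ be $\GL_n$ or $\SL_n$, and choose $i$ active for $W$. By \eqref{eq-rr} we have
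$h(W_i^*)=h>0$, so some index $j$ is active for $W_i^*$ with its dual basis. The dual $W'$
of $(W_i^*)_j$ has degree $0$, and $h(W')=h-1$ by \eqref{eq-rr}. It is the modification of
$W$ by the cocharacter $\varepsilon_i-\varepsilon_j$.

Let $G$ be $\Sp_n$ or $\SO_n$. We index the basis by $\pm1,\dots,\pm\lfloor n/2\rfloor$,
together with $0$ when $n$ is odd, so that $(e_i,e_j)$ is a unit for $j=-i$ and is zero
otherwise. The form identifies $W^*$ with $W$. Choose $L$ such that both $L$ and $L^\dagger$
are general. If $0$ were the only active index, both $W\otimes L$ and $W\otimes L^\dagger$
would have a section whose value at $x$ is a non-zero multiple of $e_0$. Their pairing would
not vanish at $x$, against Lemma~\ref{lemma-general-twist}(2). So some $i\neq0$ is active.
Let $W'$ be the modification that replaces $e_i,e_{-i}$ by $te_i,t^{-1}e_{-i}$. It comes
from a cocharacter of $T$, and contains $W_i$ with colength one.

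We claim that every section $s$ of $W'\otimes L$ lies in $W_i\otimes L$. Otherwise $s$ has a
simple pole at $x$ in the direction $e_{-i}$, and is regular in the other directions. Take
$s'\in H^0(W\otimes L^\dagger)$ with non-zero $i$-th coordinate at $x$. Then $(s,s')$ is a
differential form on $X$ with a simple pole at $x$ and no other pole, which contradicts the
residue theorem. This proves the claim, and so $h(W')=h(W_i)=h-1$.
\end{proof}

\begin{remark}
For $G=\GL_n$, the identity \eqref{eq-open-orbit} says that subtracting a suitable
permutation of the splitting type at $x$ trivializes the bundle. This is how Bolibrukh's
permutation lemma is used in \cite{AB94}.
\end{remark}

\section{Completely reducible monodromy is Fuchsian}
The following statement is more precise than Theorem~\ref{mainthm}. The bundle is altered at
one point only, and nothing is assumed about the singularities at the other points.

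\begin{theorem}\label{thm-extension}
Suppose that $X=\bbP^1$, or that $G$ is one of $\GL_n$, $\SL_n$, $\Sp_n$, $\SO_n$. Let
$E^\circ$ be a $G$-bundle on $X\setminus\{x\}$ with a rational connection $\nabla$. Assume
one of the following conditions.
\begin{enumerate}
\item[(a)] The matrix of $\nabla$ lies in $\ft\rpot$ for some frame over $\bbC\rpot$.
\item[(b)] The connection $\nabla$ is completely reducible and unramified at $x$.
\end{enumerate}
Let $r$ be the least Poincar\'e rank at $x$ among all extensions of $E^\circ$ to $X$. Then
$E^\circ$ has a semistable extension of Poincar\'e rank $r$ at $x$. If $X=\bbP^1$, it has a
trivial one.
\end{theorem}
\begin{proof}
In case (a), let $E$ be the extension determined by the frame and let $a$ be the matrix. By
Lemma~\ref{lemma-minimal-rank} we have $a\in t^{-r}\ft\pot$. The matrix on $E^\lambda$ is
$a+\lambda$, so every $E^\lambda$ has Poincar\'e rank $r$. We conclude by
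Proposition~\ref{prop-modification}.

In case (b), let $M$ be a standard Levi subgroup such that $\nabla$ is induced from an
irreducible $M$-connection. Extend the underlying $M$-bundle from the generic point to an
$M$-bundle $F^\circ$ on $X\setminus\{x\}$. By Lemmas~\ref{lemma-levi}
and~\ref{lemma-minimal-rank}, there is a frame $e$ of $F^\circ$ over $\bbC\rpot$ with matrix
$a+n$, where $a\in t^{-r}\ft\pot$ and $n\in t^{-k}(\fn\cap\fm)\pot$ for some $k\geq0$. For
$N\geq k$ we put $e_N=e\,t^{-N\delta_M}$. The matrix in this frame is
\begin{equation}\label{eq-deep}
 a-N\delta_M+n_N,\qquad n_N=\Ad(t^{N\delta_M})n\in t^{2N-k}(\fn\cap\fm)\pot.
\end{equation}
Let $F_N$ and $E_N$ be the extensions of $F^\circ$ and $E^\circ$ determined by $e_N$.

We claim that $\|E_N\|$ is bounded independently of $N$. Let $\nu_N$ be the type of the
$M$-bundle $F_N$. By \eqref{eq-deep}, a single divisor bounds the poles of the connection on
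all the $F_N$. Lemma~\ref{lemma-gaps}, applied to $M$, then bounds the non-negative numbers
$\langle\alpha,\nu_N\rangle$ for the simple roots $\alpha$ of $M$. For a character $\chi$ of
$M$, the number $\langle\chi,\nu_N\rangle=\deg F_N(\chi)$ does not depend on $N$, because
$\langle\chi,\delta_M\rangle=0$. Hence $\nu_N$ is bounded, and so are the slopes of $F_N(V)$.
The bundles $E_N(V)$ and $F_N(V)$ agree near $x$, and away from $x$ they do not depend on
$N$. The claim follows from \eqref{eq-comparison}.

Choose $c$ with $\|E_N\|\leq c$ for all $N$. Since $\Lambda_c$ is finite, \eqref{eq-deep}
allows us to fix $N$ such that $\Ad(t^{-\lambda})n_N\in\fg\pot$ for all
$\lambda\in\Lambda_c$. Proposition~\ref{prop-modification}, applied to $E_N$ and $e_N$, gives
$\lambda\in\Lambda_c$ such that $E_N^\lambda$ is semistable, and trivial if $X=\bbP^1$. The
matrix of $\nabla$ on $E_N^\lambda$ is
\begin{equation*}
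 a-N\delta_M+\lambda+\Ad(t^{-\lambda})n_N\in t^{-r}\fg\pot.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
If the local monodromy at $x\in S$ is semisimple, the logarithmic connection constructed
from Lemma~\ref{lemma-local-model} satisfies (a) at $x$.

Suppose that the Zariski closure $H$ of the image of $\rho$ is reductive. Let $M$ be minimal
among the Levi subgroups containing $H$. After conjugating $\rho$, we may assume that $M$ is
standard. In characteristic zero, a reductive subgroup of a parabolic lies in a Levi factor
of that parabolic \cite{Mos56}. So $H$ lies in no proper parabolic of $M$. Applying
Lemma~\ref{lemma-local-model} to $M$, we get an $M$-bundle with a logarithmic connection of
monodromy $\rho$ that is unramified at each $x\in S$. This connection is irreducible, since
an invariant reduction would give a proper parabolic of $M$ containing $H$. Thus the induced
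$G$-connection satisfies (b).

In both cases $r=0$. We apply Theorem~\ref{thm-extension} to the restriction of the bundle
to $X\setminus\{x\}$, which keeps the poles at the other points of $S$ logarithmic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincorollary}]
A meromorphic gauge transformation $h$ takes the germ to an irreducible $M$-connection on a
small disc around $t=0$. Extend its local system from the punctured disc to $\bbC^\times$,
and glue in the model of Lemma~\ref{lemma-local-model} for $M$ at $t=\infty$. By GAGA we get
a rational $M$-connection on $\bbP^1$. It is irreducible because its germ at $0$ is, and it
is logarithmic and unramified at $\infty$.

Take the induced $G$-bundle and reglue it at $0$ by means of $h$, so that the given frame
becomes a holomorphic frame near $0$. Theorem~\ref{thm-extension} at $x=\infty$ replaces it
by a trivial bundle with a logarithmic pole at $\infty$, without changing it elsewhere. Near
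$0$, a global frame differs from the given frame by an element of $G(\bbC\{t\})$. The matrix
in the global frame is regular on $\bbC^\times$, is bounded at $\infty$, and has a pole of
order at most $r$ at $0$. It is therefore a polynomial in $t^{-1}$ of degree at most $r$.
\end{proof}

\section{When all monodromy is Fuchsian}
Let $Z$ be the center of $G$ and $\fz$ its Lie algebra. Theorem~\ref{thm-classification} is
the combination of the three statements below.

\begin{lemma}
If $Z$ is connected and $G_\ad$ is a product of copies of $\PGL_2$, then every $\rho$ is
Fuchsian.
\end{lemma}
\begin{proof}
The group $\pi_1(\bbP^1\setminus S)$ is free, so the projection of $\rho$ to each factor
$\PGL_2$ lifts to $\GL_2$. Every representation into $\GL_2$ is Fuchsian \cite{Dek79,AB94}.
Hence the projection of $\rho$ to $G_\ad$ is Fuchsian. View the corresponding system as
having values in $[\fg,\fg]\subseteq\fg$, and let $\rho'$ be its monodromy in $G$. After
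conjugation we have $\rho=\rho'\zeta$ for a homomorphism $\zeta$ to the torus $Z$. The local
monodromies $\zeta_x$ of $\zeta$ have product $1$, so there are $R_x\in\fz$ with
$\exp(-2\pi iR_x)=\zeta_x$ and $\sum_xR_x=0$. Adding the $R_x$ to the residues gives a
Fuchsian system with monodromy $\rho$.
\end{proof}

\begin{lemma}
If $Z$ is disconnected, then some $\rho$ with $S=\{0,\infty\}$ is not Fuchsian.
\end{lemma}
\begin{proof}
Send a generator to $zu$, where $z\in Z\setminus Z^\circ$ and $u$ is regular unipotent. A
Fuchsian system with poles in $S$ is $d+R\,dt/t$ with $R\in\fg$. If its monodromy is $zu$,
the Jordan decomposition $R=R_s+R_n$ satisfies $\exp(-2\pi iR_s)=z$ and
$\exp(-2\pi iR_n)=u$. Then $R_s$ is semisimple and commutes with a regular nilpotent
element. So $R_s\in\fz$ and $z\in Z^\circ$, a contradiction.
\end{proof}

The last construction follows the principle behind Bolibrukh's counterexamples
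\cite{Bol90}: regular unipotent local monodromy and an invariant subobject together force
the exponents. We use Deligne's theorem \cite{Del70} that a linear local system with
unipotent local monodromies has a unique logarithmic extension with nilpotent residues. This
extension has degree $0$ by the residue theorem.

\begin{proposition}
If $G_\ad$ has a simple factor of rank at least two, then for every $S$ with $|S|=4$ some
$\rho$ is not Fuchsian.
\end{proposition}
\begin{proof}
Write $S=\{x_1,\dots,x_4\}$, so that $\omega(S)\cong\calO(2)$. We begin with a logarithmic
$\SL_2$-connection on $W=\calO(1)\oplus\calO(-1)$. On $\calO(1)$ take the connection with
residue $-1/4$ at each $x_j$, and on $\calO(-1)$ take its dual. As off-diagonal entries take
an isomorphism $\calO(1)\to\calO(-1)\otimes\omega(S)$ and a map
$\calO(-1)\to\calO(1)\otimes\omega(S)$. The latter is a section of $\calO(4)$, so we may
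prescribe its values at $S$ to make the four residues nilpotent. They are non-zero. Hence
the monodromy $\rho_0$ has regular unipotent local monodromies.

Let $\alpha$ be a simple root belonging to a factor of rank at least two. Let $P=MU_P$ be the
standard parabolic whose Levi factor has roots $\pm\alpha$, and let $\chi$ be the sum of the
positive roots other than $\alpha$. This is a dominant character of $P$. Every simple root
occurs in $\chi$ with a positive coefficient; for $\alpha$, this is because $\alpha+\beta$ is
a root for some simple root $\beta$.

Composing $\rho_0$ with the root homomorphism $\SL_2\to M$ sends standard generators of
$\pi_1(\bbP^1\setminus S)$ to regular unipotent elements $m_1,\dots,m_4$ of $M$ with product
$1$. The elements of $m_jU_P$ that are regular in $G$ form a non-empty open subset. The
variety
\begin{equation*}
 \Big\{(\gamma_j)\in\prod_{j=1}^4 m_jU_P \;\Big|\; \gamma_1\gamma_2\gamma_3\gamma_4=1\Big\}
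 \cong U_P^3
\end{equation*}
is irreducible and surjects onto each factor. So it has a point at which all $\gamma_j$ are
regular unipotent in $G$. This point defines $\rho\colon\pi_1(\bbP^1\setminus S)\to P$. Each
$\gamma_j$ is $P$-conjugate to an element of $U$. Hence $\rho$ is the monodromy of a
logarithmic connection on a $P$-bundle $F$ that has, at $x_j$, a frame $e_j$ whose matrix is
a constant regular nilpotent element $n_j\in\fn$. The residues on $F(\chi)$ vanish, so
$\deg F(\chi)=0$.

Suppose that $\rho$ is also the monodromy of a logarithmic connection on the trivial
$G$-bundle $E$. Both connections have regular singularities, so the horizontal isomorphism
between them over $\bbP^1\setminus S$ is meromorphic along $S$. By the Iwasawa
decomposition, $E$ has at $x_j$ a frame $e_ju_jt^{\mu_j}$ with $u_j\in U(\bbC\rpot)$ and
$\mu_j\in X_*(T)$. Let $\beta$ be a simple root. Let $n_{j,\beta}\neq0$ be the
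$\beta$-component of $n_j$, and $u_{j,\beta}$ that of $\log u_j$. By \eqref{eq-gauge}, the
$\beta$-component of the matrix in this frame is
\begin{equation*}
 t^{-\langle\beta,\mu_j\rangle}\Big(n_{j,\beta}+t\,\frac{du_{j,\beta}}{dt}\Big).
\end{equation*}
The expression in parentheses has non-zero constant term, and the matrix has no pole. We
conclude that $\langle\beta,\mu_j\rangle\leq0$ for all $\beta$ and $j$.

The same frames determine a $P$-reduction $F'$ of $E$, with
$\deg F'(\chi)=-\sum_j\langle\chi,\mu_j\rangle$. As $\chi$ is dominant, $F'(\chi)$ is a line
subbundle of the trivial vector bundle associated with the representation of highest weight
$\chi$. So its degree is at most $0$. Since every simple root occurs in $\chi$, this forces
all the $\mu_j$ to be central. The residues on $E$ then lie in $\fz\oplus\fn$, and those on
$E(\fg)$ are nilpotent. By uniqueness $F(\fg)=E(\fg)$, so $F(\fg)$ is trivial.

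Consider the $P$-submodules $\fu_P\subset\fu_P\oplus[\fm,\fm]$ of $\fg$. The associated
subbundles of $F(\fg)$ carry logarithmic connections with nilpotent residues, so they have
degree $0$. Being subbundles of a trivial bundle, they are semistable, and so is their
quotient. On the other hand, this quotient is the extension of $\Sym^2\rho_0$ with nilpotent
residues. By uniqueness it is $\Sym^2W=\calO(2)\oplus\calO\oplus\calO(-2)$, which is not
semistable.
\end{proof}

\end{document}
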